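\documentclass[a4paper,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Var{\operatorname{Var}}
\newcommand\ii{\mathrm{i}}

\title{One-dimensional particle systems with long-range\\ Riesz interaction potentials:\\ crystallization and tagged particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the one-dimensional Riesz gas with exponent $-1<s\le 1$ at an arbitrary inverse temperature $\beta>0$. For $-1<s<0$ we prove that every thermodynamic limit of the periodic gas is a crystal, that is, a uniform mixture of mutually singular translates of one periodic state. Translation symmetry is therefore broken at all temperatures, although simulations had suggested a melting transition. For $0\le s\le1$ we determine the long-time behavior of a tagged particle in the associated infinite system of interacting Brownian motions. When $0<s\le 1$ its scaling limit is fractional Brownian motion with Hurst index $s/(2+2s)$, which proves a prediction of Dandekar, Krapivsky and Mallick. When $s=0$, which is Dyson's model, we obtain the logarithmic central limit theorem for every $\beta$; this was known for $\beta=2$.
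\end{abstract}

\section{Introduction}\label{s:1}

Let $\beta>0$ and $-1<s\le1$. The Riesz potential on $\R$ with exponent $s$ is
\begin{equation}\label{:11}
\Psi(x)=\frac1s\,|x|^{-s}\quad(s\ne0),\qquad \Psi(x)=-\log|x|\quad(s=0).
\end{equation}
Place $N$ particles on a circle of length $N$ and let them interact through the periodization of $\Psi$ at inverse temperature $\beta$. We call any limit point as $N\to\infty$ a Riesz random point field (RPF). For $s=0$ the finite system is the circular $\beta$-ensemble, and the limit is the $\mathrm{Sine}_\beta$ RPF of density one \cite{ks,nakano}. For $0<s<1$ these RPFs were studied in \cite{dv,bo1,bo2}. The corresponding interacting Brownian motions are formally given by the infinite-dimensional stochastic differential equation (ISDE)
\begin{equation}\label{:12}
dX_i(t)=dB_i(t)-\frac\beta2\sum_{j\ne i}\Psi'(X_i(t)-X_j(t))\,dt\qquad(i\in\Z).
\end{equation}
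At zero temperature the particles form a lattice. We are concerned with how far a particle strays from its lattice site at positive temperature. This question has a static and a dynamic form.

The static form is the crystallization problem. The Coulomb gas $s=-1$ breaks translation symmetry at every temperature, by the work of Kunz \cite{kunz}, Brascamp--Lieb \cite{bl1} and Aizenman--Martin \cite{am}; see \cite{dd} for $-2<s\le-1$. At the other end, $\mathrm{Sine}_\beta$ is tail trivial for every $\beta$ \cite{as}. Lewin's survey \cite{lewin} raises the question of what happens for $-1<s<0$. The simulations of Lelotte \cite{lelotte} suggested a solid that melts at a finite temperature, with a fluid phase at high temperature.

The dynamic form is the tagged particle problem. For Brownian particles that interact only by collisions, the displacement at time $t$ has order $t^{1/4}$ \cite{harris}. For $s=0$ and $\beta=2$, Spohn \cite{spohn} found a mean square displacement of order $\log t$, and Osada and Suzuki \cite{os} recently proved the logarithmic central limit theorem. This is the determinantal case. For $0<s<1$, Dandekar, Krapivsky and Mallick \cite{dkm} used macroscopic fluctuation theory to predict a displacement of order $t^{s/(2+2s)}$, with the covariance of fractional Brownian motion; see also the weak-noise analysis in \cite{tls}. To our knowledge, no limit theorem for the tagged particle of \eqref{:12} has been proved in the range $0\le s\le1$ apart from $(s,\beta)=(0,2)$.

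We solve both problems for all $\beta>0$. Theorem~\ref{l:21} gives crystallization for $-1<s<0$. Theorem~\ref{l:22} couples \eqref{:12} with an explicit Gaussian field for $0\le s\le1$, and Theorem~\ref{l:23} deduces the scaling limits of the tagged particle with their exact constants.

Our use of compensated potentials echoes an idea of Osada \cite{o2}, introduced to prove the quasi-Gibbs property under soft-edge scaling. There the divergent part of a long-range interaction is linear in the particle positions. One compensates this linear term and estimates the rest of the Taylor expansion uniformly along a finite particle approximation. Here we subtract a linear term twice, expanding around the lattice.

First we compensate the energy. The resulting Hamiltonian is a convergent sum of nonnegative convex terms. Convexity then bounds the variance of every linear statistic of the displacements by a fixed multiple of its value in the harmonic crystal, whatever the temperature. This already yields Theorem~\ref{l:21}.

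Second we compensate the force. Its linear part is a discrete fractional Laplacian. The remainder is not small at a single site. However, when it is tested against a sequence $w$, it is controlled by the discrete gradient of $w$ (Proposition~\ref{l:51}). Duhamel's formula tests it against a heat kernel, whose gradient decays fast enough to make it negligible.

Section~\ref{s:2} contains the definitions and the theorems. Section~\ref{s:3} collects estimates that are uniform in $N$, and Section~\ref{s:4} proves Theorem~\ref{l:21}. The two steps of the proof of Theorem~\ref{l:22} occupy Sections~\ref{s:5} and~\ref{s:6}. Theorem~\ref{l:23} is proved in Section~\ref{s:7}, and the dynamics is constructed in Section~\ref{s:8}.

\section{Set-up and main results}\label{s:2}

Put $\alpha=1+s\in(0,2]$, so that $\Psi'(y)=-y^{-\alpha}$ and $\Psi''(y)=\alpha y^{-1-\alpha}$ for $y>0$. For an increasing sequence $x=(x_i)_{i\in\Z}$ we write
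\[
y_{i,n}=x_{i+n}-x_i,\qquad \xi_i=x_i-i,
\]
and we call the $y_{i,1}$ the gaps. The compensated potentials are
\begin{equation}\label{:21}
\widetilde\Psi_n(y)=\Psi(y)-\Psi(n)-\Psi'(n)(y-n)\qquad(n\ge1,\ y>0).
\end{equation}
They are convex and nonnegative.

For $N\ge3$, consider the increasing sequences with $x_0=0$ and $x_{i+N}=x_i+N$. Their gaps range over an open simplex of dimension $N-1$. On this simplex let
\begin{equation}\label{:22}
\mathcal H_N=\sum_{i=1}^N\sum_{n=1}^\infty\widetilde\Psi_n(y_{i,n}),\qquad
\nu_N(dx)=\frac1{Z_N}e^{-\beta\mathcal H_N(x)}dx.
\end{equation}
Since $|y_{i,n}-n|\le N$, the series and its first two derivatives converge locally uniformly. The compensating terms cancel, because $\sum_{i=1}^N(y_{i,n}-n)=0$. Hence, up to an additive constant, $\mathcal H_N$ is the usual periodic energy $\sum_{1\le i<j\le N}\Psi^N(x_j-x_i)$, where
\[
\Psi^N(x)=\Psi(x)+\sum_{m\ge1}\{\Psi(mN+x)+\Psi(mN-x)-2\Psi(mN)\}.
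\]
Thus $\nu_N$ is the periodic Riesz gas seen from one of its particles.

The gaps are stationary under $\nu_N$, so $E_{\nu_N}[y_{i,n}]=n$ and $\{\nu_N\}$ is tight on $\R^\Z$. \emph{Throughout, $\nu$ is an arbitrary weak limit point of $\{\nu_N\}$.} By Section~\ref{s:3}, the gaps under $\nu$ are positive and have mean one. The Riesz RPF $\mu$ is the translation invariant RPF with Palm measure $\nu$:
\begin{equation}\label{:23}
\int F\,d\mu=E_\nu\Big[\int_0^{x_1}F\Big(\sum_i\delta_{x_i-\theta}\Big)d\theta\Big].
\end{equation}
The same formula with $\nu_N$ gives the periodic gas, and $x_1$ is uniformly integrable by \eqref{:31} below. So the measures \eqref{:23} are exactly the limit points described in Section~\ref{s:1}.

The harmonic approximation is governed by the operator
\[
(Av)_i=\frac{\beta\alpha}2\sum_{j\ne i}\frac{v_i-v_j}{|i-j|^{1+\alpha}},
\qquad\text{with symbol}\quad
a(k)=\beta\alpha\sum_{n\ge1}\frac{1-\cos nk}{n^{1+\alpha}}.
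\]
The symbol is continuous, and it is positive on $[-\pi,\pi]\setminus\{0\}$. As $k\to0$,
\begin{equation}\label{:24}
a(k)\sim\begin{cases}\kappa|k|^\alpha&(s<1),\\ \beta k^2\log(1/|k|)&(s=1),\end{cases}
\qquad \kappa=\frac{\beta\pi}{2\,\Gamma(1+s)\cos(\pi s/2)}.
\end{equation}
In particular $1/a$ is integrable if and only if $s<0$. In that case we set
\[
K_s=\frac{\Gamma(3+s)}{4\pi}\int_{-\pi}^\pi\frac{\beta}{a(k)}\,dk,
\]
which does not depend on $\beta$.

\begin{thm}\label{l:21}
Let $-1<s<0$ and $\beta>0$. There is a stationary mixing sequence $(u_i)_{i\in\Z}$, with $Eu_0=0$, $Eu_0^2\le K_s/\beta$ and finite moments of all orders, such that the laws $\mu^\theta$ of $\sum_i\delta_{i+\theta+u_i}$ have the following properties.
\begin{enumerate}
\item[(1)] $\mu=\int_0^1\mu^\theta d\theta$. Each $\mu^\theta$ is invariant and mixing under integer translations. The measures $\mu^\theta$, $0\le\theta<1$, are mutually singular, and $\mu$ is not weakly mixing.
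\item[(2)] Under $\mu$, the variance of the number of particles in $[0,L)$ is bounded in $L$. The number of particles in a bounded interval is a.s.\ determined by the configuration outside it.
\item[(3)] If $\beta>2\pi^2K_s$, then the intensity measure of $\mu^\theta$ is not a multiple of the Lebesgue measure.
\end{enumerate}
\end{thm}

\begin{rem}
Part (1) is symmetry breaking in the sense of \cite{am,agl}, and it excludes a fluid thermodynamic limit at every temperature. For small $\beta$ we do not decide whether the periodicity is already visible in the one-point function. Heuristically its amplitude is exponentially small in a power of $1/\beta$, which would explain why simulations miss it. We consider only limits taken with periodic boundary conditions.
\end{rem}

Now let $0\le s\le1$. We give meaning to the drift in \eqref{:12} as in \cite{tsai}, by setting
\begin{equation}\label{:25}
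b_i(x)=\frac\beta2\sum_{n\ge1}\big\{y_{i-n,n}^{-\alpha}-y_{i,n}^{-\alpha}\big\}.
\end{equation}
This series converges absolutely in $L^1(\nu)$ by Lemma~\ref{l:33}. We consider continuous processes $X=(X_i(t))_{i\in\Z,\,t\in\R}$ with $X_0(0)=0$, defined under a probability measure $P$, that satisfy the following conditions.

\medskip
\noindent(H.1) For each $t$, the sequence $(X_i(t)-X_0(t))_{i\in\Z}$ has law $\nu$.

\smallskip
\noindent(H.2) There are independent two-sided standard Brownian motions $B_i$ such that
\[
X_i(t)-X_i(0)=B_i(t)+\int_0^tb_i(X(r))\,dr\qquad(i\in\Z,\ t\in\R).
\]

\noindent(H.3) For each $T$, the process $(X_i(T-t)-X_0(T))_{i,t}$ has the same law as $X$.
\medskip

These say that $X$ is a reversible solution of \eqref{:12}, in equilibrium as seen from the tagged particle $X_0$. Such a process exists for all $0\le s\le1$, $\beta>0$ and $\nu$ (Proposition~\ref{l:81}). Our theorems hold for each such process, so no uniqueness statement is needed.

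Let $p_\tau=e^{-\tau A}\delta_0$ for $\tau\ge0$, and $p_\tau=0$ for $\tau<0$. With the Brownian motions of (H.2), define
\begin{equation}\label{:26}
G_i(t)=\sum_{j\in\Z}\int_\R\{p_{t-r}(j-i)-p_{-r}(j)\}\,dB_j(r).
\end{equation}
This is a centered Gaussian field with $G_0(0)=0$. By Parseval's identity,
\begin{equation}\label{:27}
E|G_i(t)-G_j(t')|^2=\frac1{2\pi}\int_{-\pi}^\pi\frac{1-e^{-|t-t'|a(k)}\cos((i-j)k)}{a(k)}\,dk.
\end{equation}
The number of labels over which $p_\tau$ spreads is of order
\[
m(\tau)=(1+\tau)^{1/\alpha}\quad(s<1),\qquad m(\tau)=\sqrt{(1+\tau)\log(e+\tau)}\quad(s=1).
\]

\begin{thm}\label{l:22}
Let $0\le s\le1$ and $\beta>0$. Assume {\rm(H.1)} and {\rm(H.2)}. There is $C=C(s,\beta)$ such that, for all $i\in\Z$ and $t\ge0$, with $\ell=1+|i|+m(t)$,
\[
\|X_i(t)-i-G_i(t)\|\le C\varepsilon(\ell),\qquad
\varepsilon(\ell)=\begin{cases}
1&(0\le s<1/2),\\
\log\ell&(s=1/2),\\
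\ell^{\,s-1/2}&(1/2<s<1),\\
\ell^{1/2}/\log\ell&(s=1).
\end{cases}
\]
The norm is that of $L^2(P)$ if $s>0$, and that of $L^1(P)$ if $s=0$.
\end{thm}

\begin{thm}\label{l:23}
Let $0\le s\le1$ and $\beta>0$. Assume {\rm(H.1)--(H.3)}. For $t>1$ put
\[
\sigma(t)^2=\begin{cases}
\dfrac{2}{\pi^2\beta}\log t&(s=0),\\[3mm]
\dfrac{\Gamma(1/(1+s))}{\pi s\,\kappa^{1/(1+s)}}\;t^{s/(1+s)}&(0<s<1),\\[3mm]
\Big(\dfrac{2t}{\pi\beta\log t}\Big)^{1/2}&(s=1).
\end{cases}
\]
Then all moments of $X_0(t)/\sigma(t)$ converge to those of the standard Gaussian law as $t\to\infty$. Moreover, the following hold as $\lambda\to\infty$.
\begin{enumerate}
\item[(1)] If $0<s\le1$, then $X_0(\lambda\,\cdot)/\sigma(\lambda)$ converges in law in $C([0,\infty))$ to standard fractional Brownian motion with Hurst index $H=s/(2+2s)$.
\item[(2)] If $s=0$, then the finite-dimensional distributions of $(X_0(\lambda t)/\sigma(\lambda))_{t\ge0}$ converge to those of $((Z_t-Z_0)/\sqrt2)_{t\ge0}$, where the $Z_t$ are independent standard Gaussian variables.
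\item[(3)] Both {\rm(1)} and {\rm(2)} remain true under any probability measure $P'\ll P$.
\end{enumerate}
\end{thm}

\begin{rem}
Suppose one starts from $\mu$ and tags the first particle to the right of the origin. The configuration seen from that particle has law $y_{-1,1}\,d\nu$. This situation is covered by part (3).
\end{rem}

We close this section with the origins of the other ingredients. Brascamp and Lieb \cite{bl1} used log-concavity to prove order in the Coulomb case. Convexity of the ordered log-gas is central in \cite{bey}. Boursier \cite{bo1,bo2} used convexity for $0<s<1$ to obtain the order of the variance of $y_{i,n}$, its central limit theorem, and uniqueness of the limit $\mu$. Those static results are not new here. Resistance bounds for log-concave fields that are not uniformly convex appear in \cite{mp}, and the passage from bounded fluctuations to a periodic structure is due to \cite{agl}. Dyson's Brownian motion with finitely many particles was compared with a nonlocal heat equation in \cite{beyy,lsy}. For $s=0$, the ISDE was solved in \cite{o1} for $\beta=1,2,4$ and in \cite{tsai} for $\beta\ge1$.

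Below, $C$ and $c$ are positive constants that depend only on $s$, $\beta$ and the exponents in the statement at hand. They never depend on $N$. For a sequence $w$ we write $\langle w,\xi\rangle=\sum_jw_j\xi_j$, $\hat w(k)=\sum_jw_je^{\ii jk}$ and $(\nabla w)_j=w_{j+1}-w_j$.

\section{Estimates for the finite particle approximation}\label{s:3}

We use three classical facts.

\smallskip
\noindent(F.1) Marginals of log-concave functions are log-concave, and so are linear images of log-concave measures \cite{prekopa}.

\smallskip
\noindent(F.2) If a real random variable $Z$ has a log-concave law and $p\ge1$, then $\|Z-EZ\|_p\le C_p\|Z-EZ\|_2$ \cite{borell}. If in addition $Z\ge0$, then $EZ^p\le\Gamma(p+1)(EZ)^p$ \cite{bmp}.

\smallskip
\noindent(F.3) Let $e^{-U}dx$ be a probability measure on an open convex set, with $U\in C^2$ and $\nabla^2U>0$. Then $\Var F\le E\langle\nabla F,(\nabla^2U)^{-1}\nabla F\rangle$ for every locally Lipschitz $F\in L^2$ \cite{bl2}.
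\smallskip

The measure $\nu_N$ is log-concave. By (F.1) and (F.2),
\begin{equation}\label{:31}
E_{\nu_N}[y_{i,n}^p]\le\Gamma(p+1)\,n^p\qquad(p\ge1).
\end{equation}
This bound does not involve $\beta$. It implies that all moments of finite linear combinations of the $x_i$ converge along the subsequence that defines $\nu$.

\begin{lem}\label{l:31}
Let $F\in L^2(\nu_N)$ be a locally Lipschitz function of the gaps. Suppose there are measurable functions $f_{i,n}$ such that, a.e., the derivative of $F$ in every $N$-periodic direction $v$ equals
\[
\partial_vF=\sum_{i=1}^N\sum_{n\ge1}f_{i,n}\,(v_{i+n}-v_i).
\]
Then
\[
\Var_{\nu_N}F\le\frac1{\beta\alpha}\sum_{i=1}^N\sum_{n\ge1}E_{\nu_N}\big[f_{i,n}^2\,y_{i,n}^{1+\alpha}\big].
\]
\end{lem}

\begin{proof}
The compensation in \eqref{:21} does not affect second derivatives. The Hessian of $\beta\mathcal H_N$ is therefore the quadratic form
\[
Q(v)=\beta\alpha\sum_{i=1}^N\sum_{n\ge1}y_{i,n}^{-1-\alpha}(v_{i+n}-v_i)^2,
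\]
which is positive for nonconstant $v$. The integrand in (F.3) equals $\sup_v(\partial_vF)^2/Q(v)$. By the Cauchy--Schwarz inequality, it is at most $(\beta\alpha)^{-1}\sum_{i,n}f_{i,n}^2y_{i,n}^{1+\alpha}$.
\end{proof}

For $0\le s\le1$ and $n\ge1$ we set
\[
h_n=\log(n+1)\ \ (s=0),\qquad h_n=n^s\ \ (0<s<1),\qquad h_n=\frac n{\log(n+1)}\ \ (s=1).
\]

\begin{lem}\label{l:32}
{\rm(1)} Let $-1<s\le1$. If $\sum_j|w_j|(1+|j|)^{1/2}<\infty$ and $\sum_jw_j=0$, then
\begin{equation}\label{:32}
E_\nu\langle w,\xi\rangle^2\le\frac{\Gamma(3+s)}{4\pi}\int_{-\pi}^\pi\frac{|\hat w(k)|^2}{a(k)}\,dk.
\end{equation}
{\rm(2)} Let $0\le s\le1$ and $p\ge1$. Under each $\nu_N$ and under $\nu$,
\begin{equation}\label{:33}
\|y_{i,n}-n\|_p\le C\,h_n^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
First let $w$ have finite support and sum zero, and let $w^N$ be its $N$-periodization. On $N$-periodic sequences, $A$ has the eigenvalues $a(2\pi l/N)$, and its kernel consists of the constants. Hence $A\varphi=w^N$ has an $N$-periodic solution. For $N$-periodic $v$,
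\[
\langle w,v\rangle=\sum_{i=1}^N(A\varphi)_iv_i
=\frac{\beta\alpha}2\sum_{i=1}^N\sum_{n\ge1}\frac{(\varphi_{i+n}-\varphi_i)(v_{i+n}-v_i)}{n^{1+\alpha}}.
\]
So Lemma~\ref{l:31} applies to the centered variable $F=\langle w,\xi\rangle$, with the nonrandom coefficients $f_{i,n}=\frac{\beta\alpha}2n^{-1-\alpha}(\varphi_{i+n}-\varphi_i)$. Using \eqref{:31} with $p=1+\alpha$, we obtain
\begin{equation}\label{:34}
E_{\nu_N}\langle w,\xi\rangle^2\le\frac{\Gamma(3+s)}2\sum_{i=1}^N\varphi_i(A\varphi)_i
=\frac{\Gamma(3+s)}{2N}\sum_{l=1}^{N-1}\frac{|\hat w(2\pi l/N)|^2}{a(2\pi l/N)}.
\end{equation}
Since $a(k)\ge ck^2$ on $[-\pi,\pi]$, the function $|\hat w|^2/a$ is bounded. The Riemann sums thus converge, which gives \eqref{:32} for finitely supported $w$.

The square roots of both sides of \eqref{:32} are seminorms in $w$, and both are at most $C|j|^{1/2}$ for $w=\delta_j-\delta_0$. The general case of (1) follows by truncating the series $w=\sum_jw_j(\delta_j-\delta_0)$.

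For (2), take $w=\delta_n-\delta_0$ in \eqref{:34}. The function $\min(1,n^2k^2)/a(k)$ on $(0,\pi]$ changes by a bounded factor when $k$ is multiplied by a number in $[1/2,1]$. Hence, uniformly in $N$ and $n$,
\[
\Var_{\nu_N}y_{0,n}\le C\int_0^\pi\frac{\min(1,n^2k^2)}{a(k)}\,dk\le Ch_n
\]
by \eqref{:24}. Now (F.2) gives \eqref{:33} for $\nu_N$, and hence for $\nu$.
\end{proof}

We next control small distances.

\begin{lem}\label{l:33}
{\rm(1)} Let $-1<s\le1$. The density $q$ of $y_{0,1}$ under $\nu_N$ satisfies $q(y)\le Ce^{-\beta\Psi(y)}$ for $0<y\le1/4$. In particular the gaps are positive $\nu$-a.s.

\noindent{\rm(2)} Let $0\le s\le1$, $M>0$ and $p\ge0$, with $p<1+\beta$ if $s=0$. Under each $\nu_N$ and under $\nu$,
\begin{align}
\label{:35}E\big[y_{i,n}^{-p};\ y_{i,n}<n/2\big]&\le Cn^{-M},\\
\label{:36}E\big|y_{i,n}^{-\alpha}-n^{-\alpha}\big|&\le Cn^{-1-\alpha}h_n^{1/2}.
\end{align}
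\end{lem}

\begin{proof}
(1) The density $q$ is positive and log-concave on $(0,N)$, and it has mean one. We claim that the right derivative of $\log q$ at $1/2$ is at least $-2$. Otherwise $q(y)e^{2y}$ would be nonincreasing on $[1/2,\infty)$. Comparison with the exponential law of mean $1/2$ would give $E[y_{0,1}\mid y_{0,1}>1/2]\le1$, and then $Ey_{0,1}<1$. This proves the claim.

The function $\mathcal H_N-\Psi(y_{0,1})$ is still convex, so $\tilde q=qe^{\beta\Psi}$ is log-concave by (F.1). By the claim, $(\log\tilde q)'\ge-2-2^\alpha\beta$ a.e.\ on $(0,1/2)$. Thus $\tilde q(y)\le C\tilde q(y')\le Cq(y')$ for $0<y\le1/4\le y'\le1/2$. Averaging over $y'$ yields $\tilde q(y)\le C$.

(2) By (1), there is $p'>p$ for which $Ey_{i,n}^{-p'}\le Ey_{i,1}^{-p'}\le C$. By \eqref{:33} and $h_n\le Cn$, the probability of $\{y_{i,n}<n/2\}$ decays faster than every power of $n$. H\"older's inequality gives \eqref{:35}. On $\{y\ge n/2\}$ we have $|y^{-\alpha}-n^{-\alpha}|\le Cn^{-1-\alpha}|y-n|$, so \eqref{:36} follows from \eqref{:33} and \eqref{:35}. Both bounds pass to $\nu$ by Fatou's lemma.
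\end{proof}

\section{Proof of Theorem~\ref{l:21}}\label{s:4}

In this section $-1<s<0$. Let $S$ denote the shift of the gap sequence.

\begin{lem}\label{l:41}
The shift $S$ is mixing under $\nu$.
\end{lem}

\begin{proof}
Let $F$ be a smooth compactly supported function of the gaps $y_{j,1}$, $|j|\le J$, and let $(\gamma_i)$ be a finitely supported sequence. The partial derivative of $\sum_i\gamma_iF\circ S^i$ with respect to $y_{j,1}$ is bounded by $C_F\sum_{|i-j|\le J}|\gamma_i|$. Apply Lemma~\ref{l:31} with only the terms $n=1$, use \eqref{:31}, and let $N\to\infty$. This gives
\[
\Var_\nu\Big(\sum_i\gamma_iF\circ S^i\Big)\le C_F'\sum_i\gamma_i^2.
\]
Hence the spectral measure of $F-E_\nu F$ has a bounded density. By the Riemann--Lebesgue lemma, $\operatorname{Cov}_\nu(F,F\circ S^i)\to0$ as $i\to\infty$. Such functions $F$ form a dense subspace of $L^2(\nu)$, and the lemma follows by polarization.
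\end{proof}

\begin{proof}[Proof of Theorem~\ref{l:21}]
Let $\Theta_{i,L}=L^{-1}\sum_{j=1}^L\xi_{i+j}$. The Fourier transform of the averaging weights is bounded by one and tends to zero for $0<|k|\le\pi$. Since $1/a$ is integrable, \eqref{:32} and dominated convergence show that $\Theta_{i,L}$ converges in $L^2(\nu)$ as $L\to\infty$. They also show that the limit $\Theta$ does not depend on $i$. Set
\[
u_i=\xi_i-\Theta=\lim_{L\to\infty}(\xi_i-\Theta_{i,L}).
\]
Then $u_i=u_0\circ S^i$, so $(u_i)$ is stationary, and it is mixing by Lemma~\ref{l:41}. It has mean zero, and $Eu_0^2\le K_s/\beta$ by \eqref{:32}. All its moments are finite, by (F.2) applied to $\xi_0-\Theta_{0,L}$ and Fatou's lemma. Note that $i+u_i=x_i-\Theta$ is increasing in $i$.

(1) The measure $\mu^\theta$ with the integer translations is a factor of $(u_i)$, so it is invariant and mixing. Hence $\int_0^1\mu^\theta d\theta$ is translation invariant. For a bounded function $F$ of the gaps, stationarity gives
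\[
\int_0^1E_\nu\Big[\sum_i1_{[0,1)}(i+\theta+u_i)\,F\circ S^i\Big]d\theta
=\int_0^1E_\nu\Big[F\sum_i1_{[0,1)}(i+\theta+u_0)\Big]d\theta=E_\nu F.
\]
Thus $\int_0^1\mu^\theta d\theta$ has intensity one and Palm measure $\nu$, so it equals $\mu$.

Label a configuration increasingly as $(z_j)_{j\in\Z}$, and consider
\[
\Theta^\pm=\lim_{L\to\infty}\frac1L\sum_{j=1}^L(z_{\pm j}\mp j).
\]
A change of labeling adds the same integer to $\Theta^+$ and $\Theta^-$. By the ergodic theorem for $(u_i)$,
\begin{equation}\label{:41}
\Theta^+=\Theta^-\in\theta+\Z\qquad\mu^\theta\text{-a.s.}
\end{equation}
So the measures $\mu^\theta$, $0\le\theta<1$, are mutually singular. Moreover $e^{2\pi\ii\Theta^+}$ is a nonconstant eigenfunction of the translations in $L^2(\mu)$, so $\mu$ is not weakly mixing.

(2) Let $D(z)$ be the number of $i$ with $|u_i|\ge|i+\theta-z|$. The number of points $i+\theta+u_i$ in $[0,L)$ differs from $L$ by at most $1+D(0)+D(L)$. Since $Eu_0^6<\infty$,
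\[
\|D(z)\|_2\le\sum_i\nu(|u_0|\ge|i+\theta-z|)^{1/2}\le C
\]
uniformly in $z$ and $\theta$. This bounds the variance.

Given the configuration outside a bounded interval, label the particles on its left by $\dots,-2,-1$. There is exactly one way to label those on its right consecutively so that $\Theta^+=\Theta^-$. By \eqref{:41}, the first of these labels is a.s.\ the number of particles in the interval.

(3) The intensity measure of $\mu^0$ is periodic, and its first Fourier coefficient is $Ee^{2\pi\ii u_0}$. The real part of this coefficient is at least $1-2\pi^2Eu_0^2\ge1-2\pi^2K_s/\beta>0$.
\end{proof}

\section{Proof of Theorem~\ref{l:22}: the first step}\label{s:5}

From now on $0\le s\le1$. In this section we split the drift into a linear part and a remainder, and we estimate the remainder under $\nu$. In Section~\ref{s:6} we integrate that estimate in time.

The compensated force is
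\[
g_n(y)=y^{-\alpha}-n^{-\alpha}+\alpha n^{-1-\alpha}(y-n)\ \ge0.
\]
By \eqref{:33} and \eqref{:36}, $\sum_nE_\nu g_n(y_{0,n})<\infty$. Substitution in \eqref{:25} gives
\begin{equation}\label{:51}
b_i=-(A\xi)_i+\rho_i,\qquad \rho_i=\frac\beta2\sum_{n\ge1}\{g_n(y_{i-n,n})-g_n(y_{i,n})\}.
\end{equation}
For $w\in\ell^1(\Z)$ we may rearrange the sums to get
\begin{equation}\label{:52}
\langle w,\rho\rangle=\frac\beta2\sum_{n\ge1}\sum_{i\in\Z}(w_{i+n}-w_i)\,\{g_n(y_{i,n})-E_\nu g_n(y_{i,n})\}.
\end{equation}
The expectations can be inserted because they do not depend on $i$ and $\sum_i(w_{i+n}-w_i)=0$. All series in \eqref{:51} and \eqref{:52} converge absolutely in $L^1(\nu)$.

\begin{prop}\label{l:51}
Let $w\in\ell^1(\Z)$. If $0<s\le1$, then
\begin{equation}\label{:53}
\|\langle w,\rho\rangle\|_{L^2(\nu)}\le C\|\nabla w\|_{\ell^2}.
\end{equation}
If $s=0$, then for all $0<\delta\le1/4$,
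\begin{equation}\label{:54}
\|\langle w,\rho\rangle\|_{L^1(\nu)}\le C\delta^{-1}\|\nabla w\|_{\ell^2}+C\delta^{\beta/2}\|\nabla w\|_{\ell^1}.
\end{equation}
\end{prop}

\begin{proof}
Take $\delta=0$ if $s>0$. Put $g_n^\delta(y)=g_n(\max(y,\delta))$ and
\[
e_n=\sup_NE_{\nu_N}\big[g_n'(y_{0,n})^2\,y_{0,n}^{1+\alpha};\ y_{0,n}>\delta\big].
\]
With $z=y/n$ we have
\[
g_n'(y)^2y^{1+\alpha}=\alpha^2n^{-1-\alpha}(z^{-1-\alpha}-1)^2z^{1+\alpha}.
\]
For $z\ge1/2$ this is at most $Cn^{-1-\alpha}(|z-1|^2+|z-1|^3)$, because $1+\alpha\le3$. By \eqref{:33}, this region contributes at most $Cn^{-3-\alpha}h_n$ to $e_n$. For $z<1/2$ the same quantity is at most $\alpha^2y^{-1-\alpha}$. By \eqref{:35}, this region contributes at most $Cn^{-4}$ if $s>0$, and at most $C\delta^{-2}n^{-4}$ if $s=0$. Since $\sum_nn^{-1-\alpha}h_n<\infty$, we obtain
\begin{equation}\label{:55}
\sum_{n\ge1}n^2e_n\le C\quad(s>0),\qquad\sum_{n\ge1}n^2e_n\le C\delta^{-2}\quad(s=0).
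\end{equation}

Let $(\gamma_{i,n})$ be a finitely supported array, and let $F=\sum_{i,n}\gamma_{i,n}g_n^\delta(y_{i,n})$. Then $F\in L^2(\nu_N)$ by Lemma~\ref{l:33}. For large $N$, Lemma~\ref{l:31} applies with $f_{i,n}=\gamma_{i,n}(g_n^\delta)'(y_{i,n})$, where $i$ is read modulo $N$. The variance is lower semicontinuous under convergence in law, so
\[
\Var_\nu F\le\frac1{\beta\alpha}\sum_{i,n}\gamma_{i,n}^2\,e_n.
\]
Let $R^\delta$ be the right-hand side of \eqref{:52} with $g_n$ replaced by $g_n^\delta$. We apply the last bound to its partial sums and use Fatou's lemma. Since $\sum_i(w_{i+n}-w_i)^2\le n^2\|\nabla w\|_{\ell^2}^2$, this gives
\begin{equation}\label{:56}
E_\nu[(R^\delta)^2]\le C\|\nabla w\|_{\ell^2}^2\sum_{n\ge1}n^2e_n.
\end{equation}
For $s>0$, \eqref{:53} follows from \eqref{:55} and \eqref{:56}.

Let $s=0$. Since $g_n$ decreases on $(0,n)$,
\[
0\le g_n(y)-g_n^\delta(y)\le y^{-1}1_{\{y<\delta\}}\le\delta^{\beta/2}y^{-1-\beta/2}1_{\{y<n/2\}}.
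\]
By \eqref{:35}, the expectation at $y=y_{i,n}$ is at most $C\delta^{\beta/2}n^{-3}$. Together with $\sum_i|w_{i+n}-w_i|\le n\|\nabla w\|_{\ell^1}$, this yields
\[
\|\langle w,\rho\rangle-R^\delta\|_{L^1(\nu)}\le C\delta^{\beta/2}\|\nabla w\|_{\ell^1}.
\]
Adding the bound on $R^\delta$ from \eqref{:55} and \eqref{:56} proves \eqref{:54}.
\end{proof}

\section{Proof of Theorem~\ref{l:22}: the second step}\label{s:6}

Fix $i\in\Z$ and $t\ge0$, and let $\ell=1+|i|+m(t)$. For $\tau\ge0$ we write
\[
p_\tau^i=p_\tau(\cdot-i),\qquad d_\tau=p^i_{t+\tau}-p_\tau.
\]

\begin{lem}\label{l:61}
For all $\tau\ge0$,
\begin{equation}\label{:61}
\|\nabla p_\tau\|_{\ell^2}\le Cm(\tau)^{-3/2},\qquad
\|\nabla d_\tau\|_{\ell^2}\le Cm(\tau)^{-3/2}\min\{1,\ell/m(\tau)\}.
\end{equation}
If $s=0$, then also $\|\nabla p_\tau\|_{\ell^1}\le C(1+\tau)^{-1}$.
\end{lem}

\begin{proof}
By \eqref{:24}, $(1+\tau)\,a(1/m(\tau))$ lies between two positive constants, and $a(k)/k\le Ca(k')/k'$ for $0<k\le k'\le\pi$. It follows that
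\[
(1+\tau)a(k)\le Cm(\tau)|k|\quad\Big(|k|\le\frac1{m(\tau)}\Big),\qquad
(1+\tau)a(k)\ge c\,m(\tau)|k|\quad\Big(\frac1{m(\tau)}\le|k|\le\pi\Big).
\]
Since $a$ is bounded, the second inequality gives
\begin{equation}\label{:62}
\int_{-\pi}^\pi k^{2j}e^{-2\tau a(k)}dk\le Cm(\tau)^{-2j-1}\qquad(j=0,1,2).
\end{equation}
We have $\hat p_\tau=e^{-\tau a}$. The first inequality, used at time $t$, gives
\[
|\hat d_\tau(k)|\le e^{-\tau a(k)}\min\{2,\ |i||k|+ta(k)\}\le Ce^{-\tau a(k)}\min\{1,\ell|k|\}.
\]
Now \eqref{:61} follows from \eqref{:62} and Parseval's identity.

If $s=0$, then $a(k)=\beta(\pi|k|/2-k^2/4)$ for $|k|\le\pi$, which is Lipschitz on the circle. Let $f=\nabla p_\tau$ and $M=1+\tau$. The derivative of $\hat f$ is bounded by $C(1+\tau|k|)e^{-\tau a(k)}$, so $\sum_jj^2f_j^2\le C/M$ by \eqref{:62}. Splitting the sum at $|j|=M$ and using the Cauchy--Schwarz inequality, we get
\[
\|f\|_{\ell^1}\le CM^{1/2}\|f\|_{\ell^2}+CM^{-1/2}\Big(\sum_jj^2f_j^2\Big)^{1/2}\le \frac CM.\qedhere
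\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{l:22}]
Write $\xi_j(r)=X_j(r)-j$ and $\rho(r)=\rho(X(r))$. By (H.1), (H.2) and \eqref{:51},
\[
d\xi_j(r)=dB_j(r)-(A\xi(r))_j\,dr+\rho_j(r)\,dr.
\]
Here $E|\rho_j(r)|\le C$, and $E|\xi_j(r)|\le C(1+|r|+|j|^{1/2})$ by (H.2) and \eqref{:33}.

Since $\alpha\ge1$, the convolution kernel of $A$ is summable with the weight $(1+|j|)^{1/2}$. The exponential series then shows that, for every finite $T$,
\[
\sum_j(1+|j|)^{1/2}\sup_{0\le\tau\le T}\{|p_\tau(j)|+|\partial_\tau p_\tau(j)|\}<\infty.
\]
We integrate $p^i_{t-r}(j)\,d\xi_j(r)$ by parts over $[-T,t]$ and sum over $j$. The preceding bounds justify Fubini's theorem, and the terms containing $A$ cancel because $A$ is symmetric. Hence
\[
\xi_i(t)=\langle p^i_{t+T},\xi(-T)\rangle+\int_{-T}^t\langle p^i_{t-r},dB(r)\rangle+\int_{-T}^t\langle p^i_{t-r},\rho(r)\rangle\,dr.
\]
Subtracting the same identity for $\xi_0(0)=0$, we find
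\begin{equation}\label{:63}
\begin{split}
\xi_i(t)={}&\langle d_T,\xi(-T)\rangle+\int_{-T}^t\langle p^i_{t-r}-p_{-r},dB(r)\rangle\\
&+\int_0^t\langle p^i_\tau,\rho(t-\tau)\rangle\,d\tau+\int_0^T\langle d_\tau,\rho(-\tau)\rangle\,d\tau.
\end{split}
\end{equation}
Let $T\to\infty$. The entries of $d_T$ sum to zero, so (H.1) and \eqref{:32} give
\[
E\langle d_T,\xi(-T)\rangle^2\le C\ell^2\int_{-\pi}^\pi\frac{k^2}{a(k)}\,e^{-2Ta(k)}dk\longrightarrow0.
\]
The Wiener integral in \eqref{:63} converges to $G_i(t)$ in $L^2$. It remains to bound the last two terms uniformly in $T$. By (H.1), Proposition~\ref{l:51} applies to their integrands at each fixed time.

Let $s>0$. By Minkowski's inequality, \eqref{:53} and \eqref{:61}, the $L^2$ norm of these two terms is at most
\[
C\int_0^\infty m(\tau)^{-3/2}\min\{1,\ell/m(\tau)\}\,d\tau.
\]
We used here that $m(\tau)\le\ell$ for $\tau\le t$. Take $m\in[1,\infty)$ as the variable of integration. Then $d\tau=\alpha m^s\,dm$ if $s<1$, and $d\tau\le Cm\,dm/\log(1+m)$ if $s=1$. In each case the integral is at most $C\varepsilon(\ell)$.

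Let $s=0$. We use \eqref{:54} with $\delta=(1+\tau)^{-1/4}/4$. By Lemma~\ref{l:61},
\[
\|\langle p^j_\tau,\rho\rangle\|_{L^1(\nu)}\le C(1+\tau)^{-5/4}+C(1+\tau)^{-1-\beta/8}\qquad(j\in\Z).
\]
This is integrable over $[0,\infty)$. Treating the two parts of $d_\tau$ separately, we see that the last two terms of \eqref{:63} are bounded in $L^1$ by a constant.
\end{proof}

\section{Proof of Theorem~\ref{l:23}}\label{s:7}

We first compute the variance of the Gaussian approximation. By \eqref{:27} it is
\[
V(t)=EG_0(t)^2=\frac1\pi\int_0^\pi\frac{1-e^{-ta(k)}}{a(k)}\,dk.
\]

\begin{lem}\label{l:71}
We have $ct\le V(t)\le t$ for $0\le t\le1$, and $V(t)\sim\sigma(t)^2$ as $t\to\infty$.
\end{lem}

\begin{proof}
The first claim holds because $a$ is bounded. If $s=0$, then $1/a(k)=2/(\pi\beta k)+O(1)$. Splitting the integral at $k=1/t$ gives $V(t)=\frac2{\pi^2\beta}\log t+O(1)$.

If $0<s<1$, substitute $k=(\kappa t)^{-1/\alpha}z$. By \eqref{:24} and dominated convergence,
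\[
V(t)\sim\frac{t}{\pi(\kappa t)^{1/\alpha}}\int_0^\infty\frac{1-e^{-z^\alpha}}{z^\alpha}\,dz
=\frac{t}{\pi(\kappa t)^{1/\alpha}}\cdot\frac{\Gamma(1/\alpha)}s.
\]
If $s=1$, substitute $k=(t\log t)^{-1/2}z$. Then $ta(k)\to\beta z^2/2$ for fixed $z$, and $ta(k)\ge cz^{3/2}$ for $z\ge1$. Dominated convergence gives
\[
V(t)\sim\frac1\pi\Big(\frac t{\log t}\Big)^{1/2}\int_0^\infty\frac{1-e^{-\beta z^2/2}}{\beta z^2/2}\,dz
=\Big(\frac{2t}{\pi\beta\log t}\Big)^{1/2}.\qedhere
\]
\end{proof}

The next lemma uses the forward-backward decomposition of Lyons and Zheng \cite{lz}.

\begin{lem}\label{l:72}
For $p\ge1$ and $t,t'\in\R$, we have $\|X_0(t)-X_0(t')\|_p\le CV(|t-t'|)^{1/2}$.
\end{lem}

\begin{proof}
Composing two reflections in (H.3) shows that $X_0$ has stationary increments. So we may take $t'=0<t$. Set
\[
\widehat B_j=X_j(0)-X_j(t)-\int_0^tb_j(X(r))\,dr.
\]
By (H.2) and (H.3) with $T=t$, the sequence $\widehat B$ has the same law as $B(t)$, and
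\begin{equation}\label{:71}
X_j(t)-X_j(0)=\tfrac12\{B_j(t)-\widehat B_j\}.
\end{equation}
Taking $j=0$ proves the lemma for $t\le1$.

For $t\ge1$, average \eqref{:71} over $1\le j\le L$. The average has $L^p$ norm at most $C(t/L)^{1/2}$. By (H.1) and \eqref{:33}, it differs from $X_0(t)$ by at most $Ch_L^{1/2}$ in $L^p$. With $L=\lceil m(t)\rceil$, Lemma~\ref{l:71} gives $t/L+h_L\le CV(t)$ for every $s\in[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{l:23}]
In all cases $\varepsilon(1+m(t))=o(\sigma(t))$. This is clear for $s\le1/2$. For $1/2<s<1$ it holds because $s-1/2<s/2$. For $s=1$ the ratio has order $(\log t)^{-1/2}$. Hence, by Theorem~\ref{l:22},
\begin{equation}\label{:72}
\{X_0(\lambda t)-G_0(\lambda t)\}/\sigma(\lambda)\longrightarrow0\quad\text{in }L^1(P)
\end{equation}
for each $t\ge0$. The Gaussian process $G_0(\lambda\,\cdot)/\sigma(\lambda)$ has covariance
\[
\frac{V(\lambda t)+V(\lambda t')-V(\lambda|t-t'|)}{2\sigma(\lambda)^2}.
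\]
For $t,t'>0$, Lemma~\ref{l:71} shows that this converges to $\frac12(t^{2H}+t'^{2H}-|t-t'|^{2H})$ if $s>0$, and to $\frac12(1+1_{\{t=t'\}})$ if $s=0$. This proves the convergence of finite-dimensional distributions in (1) and (2). The convergence of moments follows from Lemma~\ref{l:72}.

If $s>0$, Lemma~\ref{l:71} gives $V(\lambda t)\le Ct^H\sigma(\lambda)^2$ for $0\le t\le1$ and $\lambda\ge2$. Lemma~\ref{l:72} with $p>2/H$ and Kolmogorov's criterion then give tightness in $C([0,\infty))$. This completes (1).

For (3), note that tightness and the convergence in probability in \eqref{:72} persist under $P'$. It is thus enough to treat $G_0$. The kernel of the Wiener integral $G_0(\lambda t)/\sigma(\lambda)$ is bounded in $L^2(\R\times\Z)$ and tends to zero uniformly. So it tends to zero weakly. Consequently, any finite family of these Gaussian variables is asymptotically independent of any fixed finite family of Wiener integrals. Bounded continuous functions of the latter are dense in $L^1$ of the $\sigma$-field generated by $B$. Approximating $E[dP'/dP\mid B]$ by such functions shows that the limit laws under $P'$ and $P$ agree.
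\end{proof}

\section{A process satisfying (H.1)--(H.3)}\label{s:8}

\begin{prop}\label{l:81}
For $0\le s\le1$, $\beta>0$ and every limit point $\nu$, there is a process that satisfies {\rm(H.1)--(H.3)}.
\end{prop}

\begin{proof}
On sequences with $x_{i+N}=x_i+N$ we have $b_i=-\frac\beta2\,\partial\mathcal H_N/\partial x_i$. So the equation in (H.2), with $B_{i+N}=B_i$, is an $N$-dimensional gradient diffusion with a convex potential. It has a global solution whose gaps are reversible with respect to $\nu_N$. For $s=0$ this is the circular Dyson Brownian motion, which solves the equation without a boundary term for every $\beta>0$ \cite{cl}. For $s>0$ we have $\int|\nabla\mathcal H_N|^2d\nu_N<\infty$, so the reversible diffusion never reaches the boundary of the simplex, where its density vanishes \cite{mz}.

Let $(X^N,B^N)$ be the two-sided version with stationary gaps and $X_0^N(0)=0$. Its center of mass evolves as a Brownian motion independent of the gaps. Therefore $X^N$ satisfies (H.3), and it satisfies (H.1) with $\nu_N$ in place of $\nu$. As in \eqref{:71}, we get
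\[
\|X_i^N(t)-X_i^N(t')\|_4\le C|t-t'|^{1/2}.
\]
Hence $(X^N,B^N)$ is tight in $C(\R)^\Z\times C(\R)^\Z$. Let $(X,B)$ be a limit along a subsequence on which $\nu_N\to\nu$. Conditions (H.1) and (H.3) pass to the limit. The $B_i$ are independent Brownian motions, because any finitely many of the $B_i^N$ are independent for large $N$.

By \eqref{:36}, the tail of the series \eqref{:25} is small in $L^1$, uniformly over all $\nu_N$ and $\nu$. By \eqref{:35} with some $p>\alpha$, each term is uniformly integrable. So for every $\eta>0$ there is a bounded continuous function of finitely many gaps that lies within $\eta$ of $b_i$ in $L^1(\nu)$ and in every $L^1(\nu_N)$. Replace $b_i$ by this function, pass to the limit in $N$, and then restore $b_i$. This gives
\[
E\Big|X_i(t)-X_i(0)-B_i(t)-\int_0^tb_i(X(r))\,dr\Big|\le2\eta|t|.
\]
Letting $\eta\to0$ and using continuity in $t$, we obtain (H.2).
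\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{agl} Aizenman, M., Goldstein, S., Lebowitz, J.L., \textit{Bounded fluctuations and translation symmetry breaking in one-dimensional particle systems}, J. Stat. Phys. \textbf{103} (2001) 601--618.

\bibitem{am} Aizenman, M., Martin, Ph.A., \textit{Structure of Gibbs states of one dimensional Coulomb systems}, Commun. Math. Phys. \textbf{78} (1980) 99--116.

\bibitem{as} Assiotis, T., Suzuki, K., \textit{Sine beta is tail trivial}, arXiv:2610.10849.

\bibitem{bmp} Barlow, R.E., Marshall, A.W., Proschan, F., \textit{Properties of probability distributions with monotone hazard rate}, Ann. Math. Statist. \textbf{34} (1963) 375--389.

\bibitem{borell} Borell, C., \textit{Convex measures on locally convex spaces}, Ark. Mat. \textbf{12} (1974) 239--252.

\bibitem{bey} Bourgade, P., Erd\H{o}s, L., Yau, H.-T., \textit{Universality of general $\beta$-ensembles}, Duke Math. J. \textbf{163} (2014) 1127--1190.

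\bibitem{beyy} Bourgade, P., Erd\H{o}s, L., Yau, H.-T., Yin, J., \textit{Fixed energy universality for generalized Wigner matrices}, Comm. Pure Appl. Math. \textbf{69} (2016) 1815--1881.

\bibitem{bo1} Boursier, J., \textit{Optimal local laws and CLT for the circular Riesz gas}, arXiv:2112.05881.

\bibitem{bo2} Boursier, J., \textit{Decay of correlations and thermodynamic limit for the circular Riesz gas}, arXiv:2209.00396.

\bibitem{bl1} Brascamp, H.J., Lieb, E.H., \textit{Some inequalities for Gaussian measures and the long-range order of the one-dimensional plasma}, in Functional Integration and its Applications, Clarendon Press (1975) 1--14.

\bibitem{bl2} Brascamp, H.J., Lieb, E.H., \textit{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. \textbf{22} (1976) 366--389.

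\bibitem{cl} C\'epa, E., L\'epingle, D., \textit{Brownian particles with electrostatic repulsion on the circle: Dyson's model for unitary random matrices revisited}, ESAIM Probab. Stat. \textbf{5} (2001) 203--224.

\bibitem{dkm} Dandekar, R., Krapivsky, P.L., Mallick, K., \textit{Dynamical fluctuations in the Riesz gas}, Phys. Rev. E \textbf{107} (2023) 044129.

\bibitem{dd} Dereudre, D., Digneaux, R., \textit{Rigidity of one-dimensional point processes via optimal transport}, preprint (2025).

\bibitem{dv} Dereudre, D., Vasseur, T., \textit{Number-rigidity and $\beta$-circular Riesz gas}, Ann. Probab. \textbf{51} (2023) 1025--1065.

\bibitem{harris} Harris, T.E., \textit{Diffusion with ``collisions'' between particles}, J. Appl. Probab. \textbf{2} (1965) 323--338.

\bibitem{ks} Killip, R., Stoiciu, M., \textit{Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles}, Duke Math. J. \textbf{146} (2009) 361--399.

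\bibitem{kunz} Kunz, H., \textit{The one-dimensional classical electron gas}, Ann. Phys. \textbf{85} (1974) 303--335.

\bibitem{lsy} Landon, B., Sosoe, P., Yau, H.-T., \textit{Fixed energy universality of Dyson Brownian motion}, Adv. Math. \textbf{346} (2019) 1137--1332.

\bibitem{lelotte} Lelotte, R., \textit{Phase transitions in one-dimensional Riesz gases with long-range interaction}, preprint (2023).

\bibitem{lewin} Lewin, M., \textit{Coulomb and Riesz gases: the known and the unknown}, J. Math. Phys. \textbf{63} (2022) 061101.

\bibitem{lz} Lyons, T.J., Zheng, W.A., \textit{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque \textbf{157--158} (1988) 249--271.

\bibitem{mp} Magazinov, A., Peled, R., \textit{Concentration inequalities for log-concave distributions with applications to random surface fluctuations}, Ann. Probab. \textbf{50} (2022) 735--770.

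\bibitem{mz} Meyer, P.A., Zheng, W.A., \textit{Construction de processus de Nelson r\'eversibles}, S\'eminaire de Probabilit\'es XIX, Lecture Notes in Math. \textbf{1123} (1985) 12--26.

\bibitem{nakano} Nakano, F., \textit{Level statistics for one-dimensional Schr\"odinger operators and Gaussian beta ensemble}, J. Stat. Phys. \textbf{156} (2014) 66--93.

\bibitem{o1} Osada, H., \textit{Infinite-dimensional stochastic differential equations related to random matrices}, Probab. Theory Relat. Fields \textbf{153} (2012) 471--509.

\bibitem{o2} Osada, H., \textit{Interacting Brownian motions in infinite dimensions with logarithmic interaction potentials II: Airy random point field}, Stochastic Process. Appl. \textbf{123} (2013) 813--838.

\bibitem{os} Osada, H., Suzuki, K., \textit{The singular Gaussian scaling limit for a tagged particle in the infinite-dimensional Dyson model at $\beta=2$}, arXiv:2611.08365.

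\bibitem{prekopa} Pr\'ekopa, A., \textit{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) \textbf{34} (1973) 335--343.

\bibitem{spohn} Spohn, H., \textit{Tracer dynamics in Dyson's model of interacting Brownian particles}, J. Stat. Phys. \textbf{47} (1987) 669--679.

\bibitem{tls} Touzo, L., Le Doussal, P., Schehr, G., \textit{Spatio-temporal fluctuations in the passive and active Riesz gas on the circle}, J. Stat. Phys. \textbf{192} (2025).

\bibitem{tsai} Tsai, L.-C., \textit{Infinite dimensional stochastic differential equations for Dyson's model}, Probab. Theory Relat. Fields \textbf{166} (2016) 801--850.

\end{thebibliography}
\end{document}
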